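\documentclass{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{defn}[subsection]{Definition}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{exm}[subsection]{Example}
\numberwithin{equation}{section}

\renewcommand{\P}{{\mathbb P}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\cY}{{\mathcal Y}}
\newcommand{\cZ}{{\mathcal Z}}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title{Reducible specializations and auxiliary curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By the Bertini--Noether theorem, the reducible members of a family of
polynomials form a closed subset of the parameter space. The usual bounds
for the degree of this set grow with the degree of the polynomials in every
variable. We prove that in characteristic zero only one variable matters.
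If a polynomial of degree $e$ over $k(t_1,\dots,t_m)$ depends with degree
$a$ on any number of constant parameters, then the components of
codimension $i$ of its reducible locus have total degree bounded in terms
of $a$, $e$ and $i$ alone. This includes the isolated reducible members.
As a consequence, the theorem of Fuchs, Mantova and Zannier on roots of
sparse equations holds with tensor rank in place of the number of terms.
\end{abstract}
\maketitle

\section{Introduction}

In \cite{no}, E. Noether showed that absolute reducibility of a polynomial
of given degree is detected by equations in its coefficients. So when a
polynomial depends on parameters, the values for which it factors form an
algebraic set. This is the Bertini--Noether theorem, the geometric
counterpart of Hilbert's irreducibility theorem. We study the size of this
set for polynomials of fixed degree in one variable over a field of rational
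functions. Throughout, $k$ is an algebraically closed field of
characteristic zero and $t=(t_1,\dots,t_m)$. We homogenize the
distinguished variable and work with binary forms in $X,Y$.

\begin{defn}
A family of type $(a,e)$ on $\P^n$ is a polynomial
$F\in k[\lambda,t,X,Y]$ that is homogeneous of degree $a\ge1$ in
$\lambda=(\lambda_0,\dots,\lambda_n)$ and of degree $e\ge1$ in $X,Y$.
For $1\le j\le e$, let $R_j(F)$ be the set of $\lambda\in\P^n$ for which
the member $F_\lambda$ is zero or is a product of $j$ binary forms of
positive degree over $k(t)$.
\end{defn}

These sets are closed, and $R_2(F)$ is the locus of reducible members. For
a closed set $\Sigma\subseteq\P^n$, write $\delta_i(\Sigma)$ for the sum of
the degrees of its irreducible components of codimension $i$. In particular
$\delta_n(\Sigma)$ is the number of isolated points.

The degrees of Noether's equations, and of the sharper ones of Ruppert
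\cite{ru}, grow with the degree of $F$ in $t$, which plays the role of a
height. So do the general bounds for the reducible locus; see \cite{lo} for
pencils and \cite{bdn} for several parameters. The problem considered here
is whether the height can be removed from these bounds.

Two special cases suggest that it can. In their work on B\"uchi's problem
over function fields, Vojta \cite{vo} and Pasten \cite{pa} obtain bounds
independent of the height for perfect powers in one-parameter families.
Schinzel \cite{sc}, Zannier \cite{za}, and Fuchs, Mantova and Zannier
\cite{fmz} bound the number of terms of a polynomial root of a sparse
equation independently of its degree. The first group of results concerns
pure equations with one parameter, and the second concerns families spanned
by monomials. As far as we know the general problem has been open, even for
the number of isolated squares in a linear space of polynomials of given
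dimension. Our main theorem settles it.

\begin{thm}\label{main}
For every $e$ there is an explicit integer $c(e)$ with the following
property. If $F$ is a family of type $(a,e)$ on $\P^n$, then for
$1\le j\le e$ and $1\le i\le n$,
$$\delta_i(R_j(F))\le \big(a\,c(e)\big)^i\,(i!)^{i-1}.$$
\end{thm}

\noindent
The bound does not involve $n$, $m$, or the degree of $F$ in $t$. The power
$a^i$ is best possible, and exponential growth in $i$ is unavoidable. We do
not know whether the factorial is needed.

In \S2 we show that the degree of a closed set is controlled by the number
of points in which it meets curves. In \S3 and \S4 we apply this to perfect
powers, where the estimate for curves is elementary, and we check that the
hypotheses of the theorem are necessary. In \S5 we prove the estimate for
curves in general. We then deduce that a monic factor of a monic polynomial
of bounded degree and bounded tensor rank has bounded tensor rank
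(Corollary~\ref{rank}). This contains the theorem on sparse roots of
\cite{fmz}, with an explicit bound.

Unlike the methods of \cite{no} and \cite{ru}, our argument produces no
equations for $R_j(F)$. It combines three classical devices. The first is
to pass an auxiliary curve through the points to be counted, as in Bombieri
and Pila \cite{bp}. The second is to count collisions of roots in a
one-parameter family, a form of the Riemann--Hurwitz argument familiar from
B\"uchi's problem. This is enough for pure equations. In general a cover
can split when very few of its branch points collide, and for those members
we use the Castelnuovo--Severi form of the Hodge index theorem, as in the
proof of the Hasse--Weil bound (\cite{ha}, Exercises V.1.9 and V.1.10).

\section{Auxiliary curves}

In this section we collect what we need about curves. For degrees and Chow
varieties our reference is Harris \cite{hs}. A curve in $\P^n$ is a closed
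set of pure dimension one, possibly reducible.

We first recall why $R_j(F)$ is closed. Let $V_{e,d}$ be the space of binary
forms of degree $e$ whose coefficients are polynomials of degree at most $d$
in $t$. For positive $e_1,\dots,e_j$ with sum $e$, multiplication is a
morphism
\begin{equation}\label{mult}
\P(V_{e_1,d})\times\dots\times\P(V_{e_j,d})\longrightarrow\P(V_{e,jd}),
\end{equation}
and its image is closed. By Gauss's lemma, a nonzero element of $V_{e,d}$ is
a product of $j$ forms of positive degree over $k(t)$ exactly when it lies in
one of these images. The same argument describes the points of $R_j(F)$ over
any algebraically closed field $\Omega\supseteq k$: they correspond to the
members that are zero or have at least $j$ irreducible factors over
$\Omega(t)$. Factors are always counted with multiplicity.

\begin{defn}
Let $c$ be a positive integer. A closed set $\Sigma\subseteq\P^n$ is
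$c$-bounded if every irreducible curve $\Gamma\not\subseteq\Sigma$ meets
$\Sigma$ in at most $c\deg\Gamma$ points.
\end{defn}

A set defined by forms of degree at most $c$ is $c$-bounded and satisfies
$\delta_i\le c^i$, both by B\'ezout's theorem. We will see that the first
property alone gives a bound for $\delta_i$.

\begin{lem}\label{through}
Let $n,D\ge1$ and $q=\binom{D+n}{n}-n+1$. Every set of at most $q$ points of
$\P^n$ lies on a curve of degree at most $D^{n-1}$.
\end{lem}

\begin{proof}
We may assume $n\ge2$. Take a smooth complete intersection curve defined by
$n-1$ forms of degree $D$. Its coordinate ring has dimension $q$ in degree
$D$, so it contains $q$ points imposing independent conditions on forms of
degree $D$. The forms through these points make up a space of dimension
$n-1$ whose zero locus is a curve. Both properties are open conditions on
$q$-tuples. Hence a general $q$-tuple lies in the support of an effective
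one-cycle of degree $D^{n-1}$. The Chow variety of such cycles is
projective, so the $q$-tuples with this property form a closed set. It is
therefore all of $(\P^n)^q$.
\end{proof}

\begin{prop}\label{degree}
If $\Sigma\subseteq\P^n$ is $c$-bounded, then
$\delta_i(\Sigma)\le c^i(i!)^{i-1}$ for $1\le i\le n$.
\end{prop}

\begin{proof}
A general linear subspace $\P^i$ meets the components of codimension $i$ in
exactly $\delta_i(\Sigma)$ points, and these are isolated in
$\Sigma\cap\P^i$. Put $D=c\cdot i!$, so that
$c^i(i!)^{i-1}=cD^{i-1}=D^i/i!$. We have
$$\binom{D+i}{i}\ge\frac{D^{i-1}(D+i)}{i!}\ge cD^{i-1}+i.$$
Suppose that there are $cD^{i-1}+1$ isolated points. By
Lemma~\ref{through} they lie on a curve in $\P^i$ of degree at most
$D^{i-1}$. A component of this curve that passes through an isolated point
of $\Sigma\cap\P^i$ is not contained in $\Sigma$. Together these components
therefore contain at most $cD^{i-1}$ points of $\Sigma$, a contradiction.
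\end{proof}

To work on a single curve we use heights. Let $\Gamma$ be a smooth
irreducible projective curve, and let $P$ be a nonzero polynomial in any
number of variables over $k(\Gamma)$. For $\tau\in\Gamma$, let $\ord_\tau P$
be the least order at $\tau$ of a coefficient, and put
$$h(P)=-\sum_{\tau\in\Gamma}\ord_\tau P\ \ge\ 0.$$
This measures the dependence of $P$ on the point of $\Gamma$, and is
unrelated to its degree in $t$. Scaling $P$ to have order zero at $\tau$ and
evaluating gives a nonzero polynomial $P_\tau$ over $k$, defined up to a
constant. Gauss's lemma gives
$$h(PQ)=h(P)+h(Q),\qquad (PQ)_\tau=P_\tau Q_\tau.$$
In particular a factor of $P$ has height at most $h(P)$.

\begin{lem}\label{disc}
Let $P$ be a binary form of degree $\beta\ge2$ over $k(\Gamma)$ with no
repeated factor. If $P_\tau$ has $\beta-\nu(\tau)$ distinct roots in $\P^1$,
then
$$\sum_{\tau\in\Gamma}\nu(\tau)\le(2\beta-2)\,h(P).$$
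\end{lem}

\begin{proof}
The Sylvester matrix of the two partial derivatives of $P$ has size
$2\beta-2$ and nonzero determinant $\theta\in k(\Gamma)$. The partial
derivatives of $P_\tau$ have a common factor of degree $\nu(\tau)$, so their
Sylvester matrix has corank at least $\nu(\tau)$. Hence
$\ord_\tau\theta\ge(2\beta-2)\ord_\tau P+\nu(\tau)$. Now sum over $\tau$.
\end{proof}

\section{First results and examples}

Perfect powers can be treated without any theory of surfaces, and with a
constant that does not depend on the exponent. In this section and the
next, $t$ is a single variable. For a finite-dimensional subspace
$W\subset k[t]$ and $e\ge2$, let $\Pi_e(W)\subseteq\P(W)$ be the closed set
of $e$-th powers. We regard the elements of $W$ as forms on the $t$-line of
a fixed degree divisible by $e$.

\begin{prop}\label{powers}
An irreducible curve $\Gamma_0\subseteq\P(W)$ that is not contained in
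$\Pi_e(W)$ meets it in fewer than $4\deg\Gamma_0$ points. Consequently
$$\delta_i(\Pi_e(W))\le4^i(i!)^{i-1}\qquad(i\ge1).$$
\end{prop}

\begin{proof}
Let $\Gamma$ be the normalization of $\Gamma_0$. The generic point gives a
form over $k(\Gamma)$ of height $\deg\Gamma_0$. Write it as $BE^e$, where
every root of $B$ has multiplicity less than $e$. The degree of $B$ is
positive and divisible by $e$. So the product $P$ of the distinct
irreducible factors of $B$ has degree $\beta\ge2$, and
$h(P)\le\deg\Gamma_0$.

If $\tau$ maps into $\Pi_e(W)$, then $B_\tau$ is an $e$-th power. A simple
root of $P_\tau$ would be a root of $B_\tau$ of multiplicity between $1$ and
$e-1$. So there is no simple root, and $\nu(\tau)\ge\beta/2$. The first
assertion follows from Lemma~\ref{disc}, and the second from
Proposition~\ref{degree}.
\end{proof}

\begin{exm}
For a line we recover the classical fact that a pencil containing four
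squares consists of squares. Three can occur, as
$(t^2-1)^2+(2t)^2=(t^2+1)^2$ shows. Any $20$ points of the plane lie on a
quintic, so a net of polynomials of any degree contains at most $19$
isolated squares.
\end{exm}

\begin{exm}
Let $W$ consist of all polynomials of degree at most $2i$. Then $\Pi_2(W)$
is the image of $\P^i$ under an injective morphism given by quadrics, so it
has codimension $i$ and degree $2^i$. A cone over it is a component of
$R_2(F)$ for the linear family $F=\lambda_0X^2-pY^2$, $p\in W$. Thus the
bound in Theorem~\ref{main} must be at least exponential in $i$. Raising a
general system of coordinates on $\P^n$ to the $a$-th power gives a family
of type $(a,2)$ with $\delta_i\ge(2a)^i$.
\end{exm}

\begin{exm}
The constant must depend on $e$. For $e\ge2$ the pencil
$$\lambda_0\Big(t\prod_{\nu=1}^e(X-\nu Y)+XY^{e-1}\Big)-\lambda_1Y^e$$
has an irreducible general member, and is reducible for
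$\lambda_1/\lambda_0=1,\dots,e$.

Characteristic zero is also necessary. Let $q$ be a power of an odd prime
$p$, and in characteristic $p$ let $W$ be spanned by $1,t,t^q,t^{q+1}$. A
nonzero member, viewed as a form of degree $q+1$, either has distinct roots
or equals $u^qv$ with $u,v$ linear. The squares are therefore the forms
$u^{q+1}$, and these make up a curve of degree $q+1$ in $\P^3$.
\end{exm}

\section{Further examples: squares in progressions}

Rudin \cite{rd} conjectured that an arithmetic progression of $N$ integers
contains $O(\sqrt N)$ squares. Proposition~\ref{powers} gives a bound of the
same shape for progressions of polynomials of any rank with independent
generators. Here we need the components of high codimension, which cannot be
reached by varying one parameter at a time.

\begin{thm}
Let $r\ge1$, let $p_0,\dots,p_r\in k[t]$ be linearly independent over $k$,
and let $I\subset k$ be finite and nonempty. The number of $\lambda\in I^r$
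for which $p_0+\lambda_1p_1+\dots+\lambda_rp_r$ is a square is at most
$$|I|^{\lfloor r/2\rfloor}\sum_{i=1}^r4^i(i!)^{i-1}.$$
\end{thm}

\begin{proof}
An irreducible subvariety of $k^r$ of dimension $\rho$ and degree $\delta$
contains at most $\delta|I|^\rho$ points of $I^r$. This follows by induction
on $\rho$, fixing the value of a coordinate that is not constant on the
variety. Let $W$ be the span of the $p_\nu$. By Proposition~\ref{powers}, it
suffices to show that every component of $\Pi_2(W)$ has dimension
$\rho\le r/2$.

Assume $\rho\ge1$. Squaring is an injective morphism of projective spaces,
so the square roots of the members of the component form an irreducible
variety $\cY$ of dimension $\rho$. Divide all the forms in $\cY$ by their
greatest common divisor. Their squares still span a space $W'$ of dimension
at most $r+1$, and two general members $q,q'$ of $\cY$ are now coprime. Let
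$U,U'$ be the tangent spaces of the cone over $\cY$ at $q,q'$.
Differentiating the squaring map shows that $qU$ and $q'U'$ lie in $W'$. A
form in their intersection is divisible by $qq'$ and has the same degree, so
the intersection has dimension at most one. Thus $2(\rho+1)-1\le r+1$.
\end{proof}

\section{Main theorem}

We now prove Theorem~\ref{main}. By Proposition~\ref{degree}, we have to
count the reducible members along a curve $\Gamma$, with a bound that is
linear in the degree of $\Gamma$ and independent of its genus.

The roots of the members define a Galois cover of $\Gamma\times\P^1$. If a
fixed proportion of the branch points collide over $\tau$, then
Lemma~\ref{disc} applies. If few collide and the fibre still splits, then a
component of the fibre almost avoids a large part of the ramification curve.
The Hodge index theorem allows this only for a few fibres.

The cover may be singular, so we use Mumford's intersection product
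\cite{mu} on a normal projective surface $Z$. Let
$\rho\colon\widetilde Z\to Z$ be the minimal resolution. For a Weil divisor
$C$ with strict transform $\widetilde C$, the divisor $\rho^*C$ is the
unique sum of $\widetilde C$ and an exceptional $\mathbb Q$-divisor that is
orthogonal to all exceptional curves. One sets
$C\cdot C'=\rho^*C\cdot\rho^*C'$. This is the usual product when $C$ is
Cartier.

\begin{prop}\label{facts}
Let $Z$ be a normal projective surface.
\begin{enumerate}
\item If $C,C'$ are effective and have no common component, then
$C\cdot C'$ is at least the sum of their local intersection numbers at the
smooth points of $Z$.
\item If $C$ is an irreducible curve of geometric genus $g(C)$, then
$(K_Z+C)\cdot C\ge2g(C)-2$.
\item If $A^2=A'^2=0$ and $A\cdot A'=N>0$, then the form
$$\langle C,C'\rangle=
\frac{(C\cdot A)(C'\cdot A')+(C\cdot A')(C'\cdot A)}{N}-C\cdot C'$$
is positive semidefinite.
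\end{enumerate}
\end{prop}

\begin{proof}
The intersection matrix of the exceptional curves is negative definite
\cite{mu}. Hence an exceptional $\mathbb Q$-divisor that meets every
exceptional curve nonpositively is effective. This applies to
$\rho^*C-\widetilde C$ for effective $C$, so
$C\cdot C'=\rho^*C\cdot\widetilde C'\ge\widetilde C\cdot\widetilde C'$,
which gives (1). Since $\rho$ is minimal, it also applies to
$\rho^*K_Z-K_{\widetilde Z}$. Thus
$(K_Z+C)\cdot C\ge(K_{\widetilde Z}+\widetilde C)\cdot\widetilde C$, and
adjunction gives (2). For (3), the divisor
$$C-\frac{C\cdot A'}{N}A-\frac{C\cdot A}{N}A'$$
has square $-\langle C,C\rangle$ and is orthogonal to $A+A'$, whose square
is positive. Apply the Hodge index theorem on $\widetilde Z$.
\end{proof}

Let $\Gamma$ be a smooth irreducible projective curve and put
$S=\Gamma\times\P^1$. Write $\phi_\tau=\{\tau\}\times\P^1$, let $\phi$ be
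its numerical class, and let $\ell$ be the class of
$\Gamma\times\{\mathrm{pt}\}$. Every effective divisor on $S$ is numerically
a nonnegative combination of $\phi$ and $\ell$, and
$K_S\equiv(2g(\Gamma)-2)\phi-2\ell$.

\begin{prop}\label{fibres}
Let $\pi\colon Z\to S$ be a finite Galois cover of degree $N$, where $Z$ is
normal and irreducible and $k(\Gamma)$ is algebraically closed in $k(Z)$.
Let $B$ be the reduced branch curve and $b=B\cdot\ell$. Then
$\pi^{-1}(\phi_\tau)$ is reducible for at most $c_1(N)\,b$ points $\tau$,
where $c_1(N)=17N^{2+\log_2N}$.
\end{prop}

\begin{proof}
At most $b$ of the curves $\phi_\tau$ lie in $B$, and we set these aside.
The Galois group $G$ permutes the components of any other fibre
transitively, so a component of a reducible fibre has a proper stabilizer.
Each subgroup of $G$ is generated by at most $\log_2N$ elements, so there
are at most $N^{\log_2N}$ subgroups. Fix a proper subgroup $H$. It suffices
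to show that at most $16N^2b$ points $\tau$ with $\phi_\tau\not\subseteq B$
have a component $E_\tau$ of the fibre with stabilizer $H$.

Let $H_0$ be the intersection of the conjugates of $H$. Replacing $Z,G,H$ by
$Z/H_0$, $G/H_0$, $H/H_0$ does not increase $N$ or $b$. So we may assume
that $H$ contains no nontrivial normal subgroup of $G$. We still have
$N\ge2$.

\smallskip
\noindent\emph{Collisions.}
Let $B_0$ be the union of the components of $B$ that dominate $\Gamma$, and
put $\beta=B_0\cdot\phi$. The geometric generic fibre of $Z\to\Gamma$ is an
irreducible cover of $\P^1$ of degree $N\ge2$ with $\beta$ branch points, so
$\beta\ge2$. Let $\kappa(\tau)$ be the sum of those local intersection
numbers of $B_0$ with $\phi_\tau$ that exceed one. Thus the two curves have
exactly $\beta-\kappa(\tau)$ transverse intersections. The curve $B_0$ is
defined by a binary form over $k(\Gamma)$ with no repeated factor, of degree
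$\beta$ and height $B_0\cdot\ell\le b$. Since $\kappa(\tau)\le2\nu(\tau)$,
Lemma~\ref{disc} gives
\begin{equation}\label{collisions}
\sum_\tau\kappa(\tau)\le4b\beta.
\end{equation}

\smallskip
\noindent\emph{A test divisor.}
Let $D$ be the reduced sum of the components of $\pi^{-1}(B_0)$ whose
inertia group is not contained in $H$. The inertia groups above a component
of $B_0$ form a conjugacy class of nontrivial subgroups. They generate a
normal subgroup, so they cannot all lie in $H$. Therefore
\begin{equation}\label{push}
B_0\le\pi_*D\le NB_0.
\end{equation}
We have $K_Z=\pi^*(K_S+\Delta)$, where $\Delta$ is supported on $B$ and has
coefficient $1-1/\epsilon$ along a component with ramification index
$\epsilon$. Let $C$ be a component of $D$. The Riemann--Hurwitz formula for
$C\to\Gamma$ gives $2g(C)-2\ge(2g(\Gamma)-2)\,\phi\cdot\pi_*C$. Hence, by
Proposition~\ref{facts}(2),
$$C^2\ge-(\Delta-2\ell)\cdot\pi_*C\ge-B\cdot\pi_*C.$$
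Note that the genus of $\Gamma$ has cancelled. Distinct components meet
nonnegatively, so $D^2\ge-N\,B\cdot B_0\ge-2Nb\beta$.

Let $\langle\ ,\ \rangle$ be the form of Proposition~\ref{facts}(3) for
$A=\pi^*\ell$ and $A'=\pi^*\phi$. By \eqref{push} we have $D\cdot A\le Nb$
and $\beta\le D\cdot A'\le N\beta$. Thus
\begin{equation}\label{DD}
\langle D,D\rangle\le4Nb\beta.
\end{equation}

\smallskip
\noindent\emph{A split fibre.}
Let $E=E_\tau$, so that $\pi_*E=|H|\phi_\tau$. Let $p$ be a transverse
intersection of $B_0$ and $\phi_\tau$. Choose local parameters $x,y$ at $p$
that define $\phi_\tau$ and $B$ respectively, and let $z\in E$ lie over $p$.
By purity of the branch locus and Abhyankar's lemma (\cite{sga}, X.3 and
XIII.5), the completed local ring of $Z$ at $z$ is
$k[[x,y^{1/\epsilon}]]$, where $\epsilon$ is the ramification index along
$y=0$. So $Z$ is smooth at $z$, the curve $E$ is the only component of the
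fibre through $z$, and $E\to\phi_\tau$ has ramification index $\epsilon$
there.

The inertia group of the component of $\pi^{-1}(B_0)$ through $z$ fixes $z$.
It therefore preserves $E$ and lies in $H$. This shows that $z\notin D$.
Consequently the effective divisor $\pi^*B_0-D$ meets $E$ with total
multiplicity $|H|$ above each transverse point $p$. Since
$\pi^*B_0\cdot E=|H|\beta$, Proposition~\ref{facts}(1) gives
$D\cdot E\le|H|\kappa(\tau)$. As $E\cdot A=|H|$ and $E\cdot A'=0$, we obtain
\begin{equation}\label{DE}
\langle D,E\rangle\ge|H|\Big(\frac\beta N-\kappa(\tau)\Big).
\end{equation}
Next, apply the Riemann--Hurwitz formula to $E\to\phi_\tau$, counting only
the ramification above the transverse points. This gives
$$2g(E)-2\ge|H|\big(\Delta\cdot\phi-\kappa(\tau)-2\big)
=K_Z\cdot E-|H|\kappa(\tau).$$
By Proposition~\ref{facts}(2),
\begin{equation}\label{EE}
\langle E,E\rangle=-E^2\le|H|\kappa(\tau).
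\end{equation}

\smallskip
\noindent\emph{The count.}
By \eqref{collisions}, at most $8Nb$ points have $\kappa(\tau)>\beta/(2N)$.
Take any $M\ge1$ of the remaining points that have a component $E_\tau$, and
let $E'$ be the sum of these components. Put $w=|H|\beta/(2N)$. Components
of different fibres are orthogonal for $\langle\ ,\ \rangle$, so \eqref{DE}
and \eqref{EE} give
$$\langle D,E'\rangle\ge Mw,\qquad\langle E',E'\rangle\le Mw.$$
By the Cauchy--Schwarz inequality and \eqref{DD}, $Mw\le4Nb\beta$. The
number $\beta$ cancels, leaving $M\le8N^2b$. The total is at most
$8Nb+8N^2b\le16N^2b$.
\end{proof}

We now translate this back to binary forms. Put
$$c(e)=\big\lceil\,2e\cdot e!\,(1+c_1(e!))\,\big\rceil.$$

\begin{prop}\label{curve}
Let $F$ be a nonzero binary form of degree $e$ over $k(\Gamma)[t]$, and let
$\Omega$ be an algebraic closure of $k(\Gamma)$. Suppose that $F$ has $r$
irreducible factors over $\Omega(t)$. Then $F_\tau$ has more than $r$
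irreducible factors over $k(t)$ for at most $c(e)h(F)$ points $\tau$.
\end{prop}

\begin{proof}
Let $\Sigma$ be any finite set of such points. We first reduce to $m=1$.
By Bertini's theorem (\cite{jo}, \S6), an irreducible binary form over
$\Omega(t)$ remains irreducible over $\Omega(y)$ after the substitution
$t=\alpha+y\alpha'$, for all $(\alpha,\alpha')$ in a dense open subset of
$\Omega^{2m}$. Now $k^{2m}$ is dense in $\Omega^{2m}$. So we can choose
$\alpha,\alpha'\in k^m$ such that every factor of $F$ remains irreducible
and no $F_\tau$ with $\tau\in\Sigma$ becomes zero. The substitution then
preserves $r$ and commutes with reduction at the points of $\Sigma$. It does
not increase the height or decrease the number of factors of these $F_\tau$.

So let $t$ be a single variable, and let $K$ be the splitting field of $F$
over $k(\Gamma)(t)$. Replace $\Gamma$ by the curve whose function field is
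the algebraic closure of $k(\Gamma)$ in $K$, and $\Sigma$ by its preimage.
This multiplies $h(F)$ by at most $e!$. It now suffices to prove
\begin{equation}\label{goal}
|\Sigma|\le2e\,(1+c_1(e!))\,h(F).
\end{equation}
After this change, the Galois group $G$ of $K$ over $k(\Gamma)(t)$ is also
the Galois group of $F$ over $\Omega(t)$. Hence $F=u\prod P_\nu^{m_\nu}$ with
$u\in k(\Gamma)[t]$ and $\sum m_\nu=r$, where the $P_\nu$ are pairwise
coprime forms over $k(\Gamma)[t]$ and $G$ is transitive on the roots of
each. Let $P=\prod P_\nu$ have degree $e'$. If $e'=1$, then $r=e$ and
$\Sigma$ is empty.

Otherwise let $\theta\in k(\Gamma)[t]$ be the discriminant of $P$, and let
$\Sigma_0$ be the set of $\tau$ for which $P_\tau$ has discriminant zero.
We have $\ord_\tau\theta\ge(2e'-2)\ord_\tau P$, with strict inequality on
$\Sigma_0$. Therefore
$$h(\theta)+|\Sigma_0|\le(2e'-2)h(P)\le2e\,h(F).$$
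Let $Z$ be the normalization of $S$ in $K$. Consider a prime divisor of $S$
at which $P$ can be scaled to have integral coefficients and unit
discriminant. There $K$ is unramified, and a decomposition group acts on the
roots as the Galois group of the reduced form. So the branch curve is
contained in the union of the curve defined by $\theta$, the curve
$t=\infty$, and the $\phi_\tau$ with $\tau\in\Sigma_0$. This gives
$b\le h(\theta)+|\Sigma_0|$.

Suppose that $\tau\notin\Sigma_0$ and that the fibre of $Z$ over $\tau$ is
irreducible. Its decomposition group is then $G$, so every $(P_\nu)_\tau$ is
irreducible and $\tau\notin\Sigma$. By Proposition~\ref{fibres},
$|\Sigma|\le|\Sigma_0|+c_1(e!)\,b$, and \eqref{goal} follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $\Gamma_0\not\subseteq R_j(F)$ be an irreducible curve with
normalization $\Gamma$. Let $\lambda\in k(\Gamma)^{n+1}$ represent its
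generic point. The member $F_\lambda$ is nonzero and has fewer than $j$
irreducible factors over $\Omega(t)$. For each $\tau$ we have
$$\ord_\tau F_\lambda\ge a\min_\nu\ord_\tau\lambda_\nu.$$
Equality holds unless the member of $F$ at the image of $\tau$ is zero, and
when it holds that member is $(F_\lambda)_\tau$. If $z$ is the number of
$\tau$ giving the zero member, then $h(F_\lambda)+z\le a\deg\Gamma_0$. By
Proposition~\ref{curve},
$$|\Gamma_0\cap R_j(F)|\le z+c(e)h(F_\lambda)\le a\,c(e)\deg\Gamma_0.$$
So $R_j(F)$ is $a\,c(e)$-bounded, and Proposition~\ref{degree} completes the
proof.
\end{proof}

We have made no attempt to optimize $c(e)$. The use of the theorem below
rests on the fact that a variety of small degree has a small linear span.
Let $L$ be a field containing $k$. The \emph{rank} of a polynomial over $L$
is the dimension over $k$ of the span of its coefficients. For a polynomial
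in $k[x,t]$ and $L=k(x)$, this is the tensor rank: the least number of
products $u(x)v(t)$ with that sum.

\begin{cor}\label{rank}
Let $F\in L[t,T]$ have rank $s$ and be monic of degree $e$ in $T$. Then
every factor of $F$ that is monic in $T$ has rank at most
$$2^e\,c(e)^s\,(s!)^s+s.$$
\end{cor}

\begin{proof}
We may assume that $L$ is algebraically closed. Expanding $F$ in a basis of
the span of its coefficients shows that $F\in L\otimes W$ for a subspace
$W\subset k[t,T]$ of dimension $s$. The coefficient of $T^e$ in each member
of $W$ is a constant. After homogenizing, $W$ is a family of type $(1,e)$.
Let $j$ be the number of irreducible factors of $F$. Then $F$ is an
$L$-point of some irreducible component $\cX$ of $R_j$, and
$\deg\cX\le c(e)^s(s!)^s$ by Theorem~\ref{main}.

The generic member of $\cX$ can be scaled to be monic. Over an algebraic
closure of $k(\cX)$ it is a product $P_1\cdots P_j$ of monic polynomials of
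positive degree. Let $\cZ'$ be the closure over $k$ of the point
$(P_1,\dots,P_j)$ in the source of \eqref{mult}. Multiplication maps $\cZ'$
onto $\cX$, so $F=P'_1\cdots P'_j$ for some $L$-point of $\cZ'$. By the
choice of $j$, the $P'_\nu$ are the irreducible factors of $F$.

Now let $F=PQ$ with $P,Q$ monic of positive degree. Up to a constant, $P$ is
the product of some of the $P'_\nu$. Grouping the factors accordingly maps
$\cZ'$ onto an irreducible subvariety $\cZ$ of a product of two projective
spaces, and $(P,Q)$ is an $L$-point of $\cZ$. The map $\cZ\to\cX$ has degree
at most $2^e$, since the generic member has at most $2^e$ monic factors. It
is given by bilinear forms with no common zero. Hence $\cZ$ has degree at
most $2^e\deg\cX$ in the Segre embedding.

The cone over an irreducible projective variety of dimension $\rho$ and
degree $\delta$ spans a vector space of dimension at most $\delta+\rho$
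(\cite{hs}, Lecture 18). So the products of a coefficient of $P$ with a
coefficient of $Q$ span a space of dimension at most $2^e\deg\cX+s$ over
$k$. One coefficient of $Q$ is $1$, so this bounds the rank of $P$.
\end{proof}

\begin{exm}
Let $f\in k[t,T]$ be monic of degree $e$ in $T$ and involve at most $s$
monomials in $t$. Suppose that $f(t,g)=0$ with $g\in k[t]$. Take
$L=k(x_1,\dots,x_m)$ and replace each $t_\nu$ by $x_\nu t_\nu$. Then $f$
acquires rank at most $s$, while the rank of $T-g$ is at least the number of
terms of $g$. By Corollary~\ref{rank}, $g$ has at most
$2^ec(e)^s(s!)^s+s$ terms. The existence of a bound depending only on $e$
and $s$ is the theorem of Fuchs, Mantova and Zannier \cite{fmz}. The case
$f=T^e-g^e$ is the conjecture of R\'enyi and Erd\H{o}s proved in \cite{sc}.

If we replace $t$ by $x+t$ instead, the rank of a polynomial becomes the
dimension of the span of its partial derivatives of all orders in $t$. So
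this dimension for $g$ is bounded in terms of $e$ and the corresponding
dimension for $f$.
\end{exm}

\begin{exm}
By a theorem of Nisan \cite{ni}, the least width of a read-once oblivious
algebraic branching program for a polynomial, in a given order of the
variables, is its largest tensor rank across a cut of that order. Suppose
that $f_1,\dots,f_e$ have width at most $w$ in a common order, and that a
polynomial $g$ satisfies
$$g^e+f_1g^{e-1}+\dots+f_e=0.$$
Apply Corollary~\ref{rank} at each cut, with $s\le ew+1$. It shows that the
width of $g$ is bounded in terms of $w$ and $e$, whatever the degrees and
the number of variables. No such bound holds for arbitrary factors:
$x^d-t^d$ has rank $2$, and its quotient by $x-t$ has rank $d$. See
\cite{an} for the failure of closure under factoring in this model.
\end{exm}

\end{document}
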